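\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pv}{p.v.}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Spiral vortex sheets with any number of branches]{Algebraic spiral vortex sheets of 2-D incompressible Euler equations with any number of branches}
\author{Claude}
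\date{Autonomous unpublished manuscript}

\begin{abstract}
Shao, Wei and Zhang constructed $m$-fold self-similar spiral vortex sheets $r\sim\theta^{-\mu}$ for $m$ above a threshold depending on $\mu>1/2$. We construct such sheets for every $m\ge1$, provided that $2-1/\mu\le\varepsilon_*m$ with an absolute constant $\varepsilon_*>0$. This gives single- and double-branched spirals for $\mu$ near $1/2$, and a threshold independent of $\mu$. The condition is optimal up to the constant: for $m\ge2$ and $2-1/\mu>m/2$ there is no monotone spiral. We also construct spirals without symmetry, issued from any finite set of rays with strengths of either sign and nonzero sum.
\end{abstract}

\maketitle

\section{Introduction}

We study the 2-D incompressible Euler equations
\begin{equation}\label{Euler}
\partial_tu+\dv(u\otimes u)+\nabla P=0,\qquad \dv u=0,\qquad t>0,\quad z\in\R^2\simeq\CC,
\end{equation}
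for vortex sheets, that is, for flows whose vorticity is a measure carried by curves. If the vorticity has one sign, Delort's theorem \cite{De} provides a global weak solution, but it does not say that the vorticity stays on curves. The curves themselves obey the Birkhoff-Rott equation, which is ill-posed because of the Kelvin-Helmholtz instability; see \cite{Wu}.

Since Kaden \cite{Ka}, the roll-up of a sheet has been described by self-similar algebraic spirals $r\sim\theta^{-\mu}$. The classical examples have one branch (the edge of a sheet) or two branches (an interior point). They were studied asymptotically and numerically by Moore \cite{Mo}, Pullin \cite{Pu}, and Pullin and Phillips \cite{PP}.

Algebraic spirals with distributed vorticity were constructed by Elling \cite{E1,E2} under high rotational symmetry, by Shao, Wei and Zhang \cite{SWZ1} under any symmetry of order at least two, and by Choi \cite{C1} without symmetry. The paper \cite{SWZ1} also obtains weak solutions from certain measure data. Self-similar solutions from large data were constructed in \cite{C2,HQSZ}. These results do not produce solutions of the Birkhoff-Rott equation.

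For that equation, the idea of using a large number $m$ of identical branches goes back to Elling; see the introduction of \cite{E1}. The work closest to ours is that of Shao, Wei and Zhang \cite{SWZ2}. They prove that for each $\mu>1/2$ an $m$-fold algebraic spiral vortex sheet exists if $m>m_*(\mu)$, and they conjecture that their theorem holds for every $m\ge2$.

\subsection{Main results}
Let $\mu>1/2$ and $p:=2-1/\mu\in(0,2)$. Let $m>p$ be an integer and $\xi_m:=e^{2\pi\ii/m}$. Take distinct angles $\alpha_1,\dots,\alpha_N\in[0,2\pi/m)$ and nonzero real numbers $c_1,\dots,c_N$, with
\[\sum_jc_j=1,\qquad M:=\sum_j|c_j|.\]
The initial vorticity has line density $m^{-1}c_j|z|^{1-1/\mu}$ on each of the rays $\xi_m^ke^{\ii\alpha_j}\R_+$, $0\le k<m$. In the circulation parameter $\Gamma>0$, the Birkhoff-Rott problem reads
\begin{equation}\label{BR}
\begin{aligned}
\partial_tZ_j^*(t,\Gamma)&=\frac1{2\pi\ii}\sum_{l=1}^Nc_l\pv\int_0^\infty\frac{Z_j(t,\Gamma)^{m-1}\dd\Gamma'}{Z_j(t,\Gamma)^m-Z_l(t,\Gamma')^m},\\
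Z_j(0,\Gamma)&=e^{\ii\alpha_j}(p\Gamma)^{1/p}.
\end{aligned}
\end{equation}
For $N=1$ and $\alpha_1=0$ this is the problem of \cite{SWZ2}, with $\Gamma$ replaced by $-\Gamma$. We look for self-similar solutions
\begin{equation}\label{ansatz}
Z_j(t,\Gamma)=t^\mu\big(z_c+z_j(\gamma)\big),\qquad\gamma=t^{1-2\mu}\Gamma,\qquad z_j=r_je^{\ii(\alpha_j+\theta_j)}.
\end{equation}
The center $z_c$ is $0$ if $m\ge2$, and it is an unknown if $m=1$. A solution of \eqref{BR} of this form is called a \emph{spiral solution} if it has the following properties.
\begin{enumerate}[(S1)]
\item $z_j\in C^{1,1/2}_{\rm loc}(\R_+)$, $z_j'\ne0$, and the $mN$ curves $\xi_m^kz_j$ are simple and pairwise disjoint. We have $r_j\sim\gamma^{1/p}$ and $\theta_j(+\infty)=0$. The angle $\theta_j$ is strictly decreasing for small $\gamma$, and $\lim_{\gamma\to0}\theta_j^\mu r_j=B$ for some $B>0$ independent of $j$.
\item If $m\ge2$, then $\theta_j$ is a decreasing bijection of $\R_+$ and $\theta_j^\mu r_j\sim1$.
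\item If $m\ge3$, then $r_j$ is an increasing bijection of $\R_+$, and $\theta_j^{\mu+1}\,\mathrm dr_j/\mathrm d\theta_j$ is bounded and tends to $-\mu B$ as $\gamma\to0$.
\item The Biot-Savart velocity of the sheets belongs to $C([0,\infty);L^2_{\rm loc}(\R^2))$ and is a weak solution of \eqref{Euler} in the whole plane.
\end{enumerate}

There is an absolute constant $\varepsilon_*>0$ for which the next two theorems hold.

\begin{theorem}\label{T1}
Let $N=1$, $m\ge1$ and $\mu>1/2$. If
\[2-1/\mu\le\varepsilon_*m,\]
then \eqref{BR} has a spiral solution.
\end{theorem}

\begin{theorem}\label{T2}
Let $N,m\ge1$ and $\mu>1/2$. If $M^2(2\mu-1)\le\varepsilon_*m$, then \eqref{BR} has a spiral solution, whatever the angles $\alpha_j$.
\end{theorem}

The condition in Theorem \ref{T1} cannot be dropped.

\begin{theorem}\label{T3}
Let $N=1$, $m\ge2$ and $2-1/\mu>m/2$. Then \eqref{BR} has no solution \eqref{ansatz} such that $z_1\in C^1$, $z_1'\neq0$, $r_1$ is strictly increasing, and $\theta_1$ is non-increasing for large $\gamma$.
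\end{theorem}

We comment on these statements.
\begin{enumerate}[1.]
\item For $N=1$ and $m\ge3$, (S1)--(S3) contain the properties asserted in \cite[Theorem 1.1]{SWZ2}. That theorem therefore holds for all $\mu>1/2$ at once if $m\ge2/\varepsilon_*$, and for all $m\ge3$ if $\mu$ is close to $1/2$.
\item For $\mu$ close to $1/2$, Theorem \ref{T1} includes $m=1$ and $m=2$. We know of no earlier proof that single- or double-branched algebraic spiral sheets exist. Theorem \ref{T2} with $m=1$ requires no symmetry, no sign condition and no lower bound on the angles between the rays.
\item By Theorem \ref{T3}, the conjecture of \cite{SWZ2} fails, among regular curves, for $m=2$, $\mu>1$ and for $m=3$, $\mu>2$. Spirals whose angle is not monotone are not excluded.
\item We do not compute $\varepsilon_*$ and we do not prove uniqueness. The range $\varepsilon_*m<p\le m/2$ is left open. It concerns finitely many $m$, and it contains Kaden's original case $m=1$, $\mu=2/3$.
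\end{enumerate}

\subsection{Difficulties and key ideas}
The proof in \cite{SWZ2} expands the Cauchy kernel in a geometric series, which requires $r$ to be monotone along the sheet. One should not expect this when $m\le2$ (Remark \ref{R}). For Theorem \ref{T2} we instead cut the spiral into single turns. The Cauchy integral of one turn is H\"older continuous on each side of it, hence along every curve that does not cross it, however close that curve is. To prevent crossings, we spread each sheet over a thin bundle of pseudo-streamlines, the curves on which Elling's coordinates \cite{E1} are based. We then apply Schauder's theorem to the velocity. A fixed point argument through transport is also used in \cite{HQSZ}, and the use of tangential regularity is in the spirit of Chemin \cite{Ch}. Our estimates involve only the $L^1$ norm of the angular density, so they survive when the bundles collapse. For $m=1$ the center is determined by subtracting the velocity at the origin, which is an oscillatory integral.

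For fixed $m$ and large $\mu$ there is a different obstacle. The self-induced radial drift is small, but it acts over so many scales that it cannot be treated as an error. We compare the sheet with a logarithmic spiral of slowly varying pitch, and we use that this drift has a favorable sign (Lemma \ref{L.G0}).

\subsection{Notations and conventions}
\begin{itemize}
\item $\R_+=(0,\infty)$, and $z^*$ is the conjugate of $z$.
\item We write $\zeta=x+\ii y$, and likewise $\zeta'$ and $\wt\zeta$. For $F$ on the cylinder $\CC/2\pi\ii\Z$, $\av F(x)$ is the mean in $y$, and $F_{\ne}:=F-\av F$.
\item In Sections \ref{S3}, \ref{S4} and \ref{S6}, the constants in $\lesssim$, $\sim$ and $O$ are absolute unless otherwise stated. Elsewhere they may depend on $\mu,m,c_j,\alpha_j$.
\end{itemize}

\section{A road map of the proof}

\subsection{Self-similar formulation}
Given a profile $(z_c,z_1,\dots,z_N)$, define the velocity $v$ relative to the center by
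\begin{equation}\label{v}
\big(v(z)+\mu z_c\big)^*=\frac1{2\pi\ii}\sum_jc_j\int_0^\infty\frac{z^{m-1}\dd\gamma}{z^m-z_j(\gamma)^m},
\end{equation}
with the principal value on the sheets. The first line of \eqref{BR} becomes
\begin{equation}\label{ssBR}
\mu z_j-(2\mu-1)\gamma z_j'=v(z_j).
\end{equation}
The self-similar form of \eqref{Euler} is
\begin{equation}\label{ssE}
\operatorname{curl}\big[\dv\big(v\otimes(v-\mu z)\big)+(3\mu-1)v\big]=0
\end{equation}
in the sense of distributions, where the divergence acts on the second factor.

\subsection{Logarithmic coordinates and Kaden's spiral}
Put
\[\beta=\frac pm,\qquad\kappa=\frac2m,\qquad\nu=\kappa-\beta=\frac1{\mu m},\qquad T(x)=e^{-\nu x},\]
and change variables by
\[z=e^{\zeta/m},\qquad v(z)^*=\frac{\mu V(\zeta)}{\ii z}.\]
Thus $|z|^2=e^{\kappa x}$, $|z|^p=e^{\beta x}$ and $T=|z|^{-1/\mu}$. Write $z_j=e^{\zeta_j/m}$, and let $\Omega$ be the measure on the cylinder equal to $c_j\dd\gamma/(2\pi\mu)$ on $\zeta_j$. Then \eqref{v} reads
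\begin{equation}\label{V}
V(\zeta)=\int\frac{\mathrm d\Omega(\wt\zeta)}{1-e^{\wt\zeta-\zeta}}+ce^\zeta,\qquad c=-\ii z_c^*.
\end{equation}
The kernel has mean $\mathbf 1_{\wt x<x}$ in $y$. So for any real $\Omega$ we have $\av V(x)=\Omega(\{\wt x<x\})$ and $V=\Psi_x-\ii\Psi_y$, with $\Psi$ real and periodic and $\Delta\Psi=2\pi\Omega$.

The \emph{pseudo-streamlines} are the integral curves of $(v-\mu z)/(\mu m)$. They solve
\begin{equation}\label{ODE}
\dot\zeta=-1+\ii e^{-\kappa x}V(\zeta)^*,
\end{equation}
where the dot is $\mathrm d/\mathrm d\sigma$. With $\gamma=2\pi\mu e^{-\beta\sigma}$, equation \eqref{ssBR} is exactly \eqref{ODE} for $\zeta_j$, with the principal value of $V$. The radial vortex $V=e^{\beta x}$ solves \eqref{ssE}. Its pseudo-streamlines are Kaden's spirals
\begin{equation}\label{Kaden}
\zeta=-\sigma+\ii\big(\phi+e^{\nu\sigma}/\nu\big),\qquad\phi\in\R.
\end{equation}

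\subsection{Existence results for the profiles}
Let $v_{\ne}$ be the part of $v$ corresponding to $V_{\ne}$. We call a profile \emph{admissible} if it satisfies (S1)--(S3), if $\gamma^{-1/p}r_j$ has a limit $d>0$ independent of $j$ as $\gamma\to\infty$, and if
\begin{equation}\label{adm}
|v+\mu z_c|\lesssim|z|^{p-1},\qquad|v_{\ne}|\lesssim|z|^{1/2}\ \ (|z|<1),\qquad|z_j'|\gtrsim1/r_j\ \ (r_j<1).
\end{equation}

\begin{proposition}\label{P1}
There is an absolute $\varepsilon_1>0$ such that, if $M^2\beta\kappa/\nu\le\varepsilon_1$, then some admissible profile satisfies \eqref{ssE} in $\CC\setminus\{0\}$.
\end{proposition}

\begin{proposition}\label{P2}
There is an absolute $m_0$ such that, if $N=1$, $m\ge m_0$ and $\mu>1/2$, then some admissible profile satisfies \eqref{ssBR}.
\end{proposition}

\begin{proposition}\label{P3}
An admissible profile satisfies \eqref{ssBR} if and only if it satisfies \eqref{ssE} in $\CC\setminus\{0\}$. If it does and $d=p^{1/p}$, then \eqref{ansatz} is a spiral solution.
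\end{proposition}

Proposition \ref{P1} is proved in Sections \ref{S3}--\ref{S5}, Proposition \ref{P2} in Section \ref{S6}, and Proposition \ref{P3} in Section \ref{S7}.

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}
The scaling $(z_c,z_j(\gamma))\mapsto(\lambda z_c,\lambda z_j(\gamma/\lambda^2))$ preserves \eqref{ssBR} and admissibility, and it multiplies $d$ by $\lambda^{1-2/p}$. So we can always arrange that $d=p^{1/p}$. Since $\beta\kappa/\nu=2(2\mu-1)/m$, Propositions \ref{P1} and \ref{P3} give Theorem \ref{T2} with $\varepsilon_*=\min\{\varepsilon_1/2,1/m_0\}$.

For $m\ge m_0$, Theorem \ref{T1} follows from Propositions \ref{P2} and \ref{P3}. For $m<m_0$ its hypothesis gives $p\le1$, hence $\mu\le1$ and $2\mu-1=\mu p\le\varepsilon_*m$. Then Theorem \ref{T2} applies with $M=1$. \qed

\section{Cauchy integrals along spirals}\label{S3}

By a \emph{graph} we mean a $C^1$ curve $\Sigma\subset\CC$ parametrized by $\ell=y-x\in\R$, with $|\mathrm d\zeta/\mathrm d\ell|\le4$. Two points are \emph{not separated} by $\Sigma$ if, for each $n\in\Z$, they lie in the same component of $\CC\setminus(\Sigma+2\pi\ii n)$.

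Let $Y>0$ be a weight on $\Sigma$ with $Y(\ell)\sim Y(\ell')$ for $|\ell-\ell'|\le1$. We write $f=\cO(Y)$ if
\[|f(\ell)|\lesssim Y(\ell),\qquad|f(\ell)-f(\ell')|\lesssim Y(\ell)|\ell-\ell'|^{1/2}\quad\text{for }|\ell-\ell'|\le1.\]
For $\iota\in\{0,1\}$ define
\[K_\iota(\xi)=\frac1{1-e^\xi}+\iota e^{-\xi},\qquad\cC_\iota f(\zeta)=\int_\Sigma K_\iota(\wt\zeta-\zeta)f(\wt\zeta)\dd\wt\zeta.\]
With $k_0(s)=e^{-|s|}$ and $k_1(s)=\min\{e^{-s},e^{-2s}\}$ we have
\begin{equation}\label{kernel}
|K_\iota(\xi)-\mathbf1_{\Re\xi<0}|+|K_\iota'(\xi)|\lesssim k_\iota(\Re\xi)\qquad\text{for }|\Re\xi|\ge1.
\end{equation}

\begin{lemma}\label{L.C}
Let $f=\cO(Y)$. Suppose that $\int_{\wt x<x}Y\dd\ell$ and $I(x):=\int k_\iota(\wt x-x)Y\dd\ell$ are finite, both integrals being taken over the $1$-neighborhood in $\ell$ of the support of $f$. Then $\av{\cC_\iota f}(x)=\int_{\wt x<x}f\dd\wt\zeta$, and
\[|(\cC_\iota f)_{\ne}(\zeta)|\lesssim I(x),\qquad|\cC_\iota f(\zeta)-\cC_\iota f(\zeta')|\lesssim I(x)|\zeta-\zeta'|^{1/2}\]
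whenever $\zeta,\zeta'$ are not separated by $\Sigma$ and $|\zeta-\zeta'|\le4$.
\end{lemma}

\begin{proof}
The formula for the mean follows from Fubini's theorem. For the estimates, a partition of unity in $\ell$ reduces matters to $f=\cO(1)$ supported in an arc of $\ell$-length $1$ through a point $\zeta_1$, with $k_\iota(x_1-x)$ in place of $I(x)$. If $|x_1-x|\ge10$, we use \eqref{kernel}. Otherwise the kernel is the sum of a bounded number of terms $(\zeta+2\pi\ii n-\wt\zeta)^{-1}$ and of a function bounded in $C^1$.

It remains to see that $F(\zeta)=\int_\Sigma f\dd\wt\zeta/(\wt\zeta-\zeta)$ is bounded in $C^{1/2}$ on each side of $\Sigma$. This is the Plemelj-Privalov theorem, and we recall why the constant is absolute. If $\zeta_0\in\Sigma$ is nearest to $\zeta$, then
\[|F'(\zeta)|=\Big|\int_\Sigma\frac{f(\wt\zeta)-f(\zeta_0)}{(\wt\zeta-\zeta)^2}\dd\wt\zeta\Big|\lesssim|\zeta-\zeta_0|^{-1/2}.\]
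Integrating along paths that leave $\Sigma$ in the direction $\pm(1+\ii)$ gives the H\"older bound. The bound on $F$ follows, since $|F|\lesssim1$ at distance at least $1$ from $\Sigma$.
\end{proof}

The lemma makes no assumption on the distance between the turns of the spiral.

\section{The regularized problem}\label{S4}

\subsection{Weights and the class of velocities}
Assume that $\beta\le1/5$. Let $b=1$ if $m\ge3$, and $b=3/4$ if $m\le2$. Let $\iota_m=1$ if $m=1$, and $\iota_m=0$ otherwise. Put
\[\Lambda=\max\{1,T\},\qquad w=e^{\beta x}\Lambda^{-b},\qquad W=\begin{cases}e^x&\text{if $m=1$ and $x\ge0$},\\ w&\text{otherwise}.\end{cases}\]
These weights vary by bounded factors on unit intervals. We have $w\le W$ and
\begin{equation}\label{W1}
e^{-\kappa x}W=\Lambda^{1-b}\quad(x\le0),\qquad e^{-\kappa x}W\le T^{1/2}\quad(x\ge0).
\end{equation}
Let $W_\iota(x)=\int_\R k_\iota(\wt x-x)w(\wt x)\dd\wt x$. Then
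\begin{equation}\label{W2}
w\lesssim W_\iota,\qquad W_0\lesssim e^{\beta x},\qquad W_{\iota_m}\lesssim W.
\end{equation}
For the last bound, note that $w'/w=\beta$ on $x>0$ and $w'/w=\beta+b\nu$ on $x<0$. The latter number is at most $4/5$ if $m\ge2$, and it lies in $[3/2,8/5]$ if $m=1$.

Let $\eta_0\le1/10$ be a small absolute constant, on which the implicit constants below do not depend. Set
\[\eta=\frac{\eta_0\nu}{\kappa M}\le\eta_0.\]
For a function $D$ on the cylinder define
\[\|D\|=\max\Big\{10\sup_x\frac{|\av D(x)|}{w(x)},\ \ \frac1\eta\sup_{|x-x'|\le\Lambda(x)^{-b}}\frac{|D(\zeta)-D(\zeta')|}{W(x)}\Big\}.\]
The second supremum puts no restriction on $y$ and $y'$, so $|D_{\ne}|\le\eta W\|D\|$.

For $L\ge1/\beta$, let $\mathcal D_L$ be the set of functions $D=\Phi_x-\ii\Phi_y$, with $\Phi$ real and $C^1$ on the cylinder, such that
\[\|D\|\le1,\qquad D=0\ \text{ for }|x|\ge2L,\qquad\bar\partial D\in L^\infty.\]
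Such a $D$ is log-Lipschitz. In the rest of this section, $D\in\mathcal D_L$ and $V=e^{\beta x}+D=\Psi_x-\ii\Psi_y$. We denote by $\zeta_\phi(\sigma)$ the unique solution of \eqref{ODE} that equals \eqref{Kaden} for $\sigma\le-2L$. Note that $\zeta_{\phi+2\pi}=\zeta_\phi+2\pi\ii$.

\subsection{Pseudo-streamlines}

\begin{lemma}\label{L.flow}
Each $\zeta_\phi$ is defined on $\R$ and traces a graph. Moreover:
\begin{enumerate}[\rm(i)]
\item $|\dot\zeta+1-\ii T|\le\Lambda^{1-b}/5$ and $\dot\ell\sim|\dot\zeta|\sim\Lambda$. If $m\ge2$ or $x\le0$, then $\dot y\sim T$. If $m\ge3$, then $|\dot x+1|\le\eta$.
\item There is a number $s_\phi=O(\eta/\nu)$ such that
\[|x+\sigma-s_\phi|\lesssim\frac\eta\nu\Lambda^{-b},\qquad|x+\sigma|\lesssim\frac\eta\nu T^{1/2},\qquad|\nu(y-\phi)-T|\lesssim T^{1/2}.\]
\item If $\Lambda(x_0)^{-b}\le R\le1$, the times at which $|x-x_0|\le R$ lie in an interval of length $O(R)$, on which $|x-x_0|\lesssim1$.
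\item The map $(\sigma,\phi)\mapsto\zeta_\phi(\sigma)$ is a homeomorphism of $\R^2$ onto $\CC$. It carries $e^{-\kappa\sigma}\dd\sigma\dd\phi$ to $e^{\kappa x}\dd x\dd y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\dot\zeta+1-\ii T=\ii e^{-\kappa x}D^*$, with $|D|\le w/10+\eta W$ and $|\Im D|\le\eta W$. By \eqref{W1} this gives (i), with $\dot\ell\ge\Lambda/2$ and $|\dot\zeta|\le2\Lambda$.

For $x\ge0$ we have $|\dot x+1|\le\eta T^{1/2}$ and $|\dot y|\lesssim T^{1/2}$. So the curve crosses $x=0$ exactly once, and before that time the last two bounds in (ii) follow by integration.

After the crossing $x$ need not be monotone, and we replace it by the solution $\hat x$ of $\av\Psi(\hat x)=\Psi(\zeta)$. Since $\av\Psi'=\av V\sim e^{\beta x}$ and $|\Psi_{\ne}|\lesssim\eta w$, this solution exists and
\begin{equation}\label{hat1}
|\hat x-x|\lesssim\eta\Lambda^{-b}.
\end{equation}
By \eqref{ODE},
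\begin{equation}\label{Psi}
\frac{\mathrm d}{\mathrm d\sigma}\Psi(\zeta)=-\Psi_x=-e^{\kappa x}\dot y.
\end{equation}
The definition of $\|D\|$ and \eqref{hat1} give $|\Psi_x(\zeta)-\av V(\hat x)|\lesssim\eta w$. Hence
\begin{equation}\label{hat2}
|\mathrm d\hat x/\mathrm d\sigma+1|\lesssim\eta\Lambda^{-b}\sim\eta e^{b\nu\hat x}.
\end{equation}
So the solution is global and $\hat x+\sigma$ has a limit $s_\phi$. Integrating \eqref{hat2} gives the bound on $s_\phi$ and the first bound in (ii). Put $T_\phi=e^{\nu(\sigma-s_\phi)}$. Since $\kappa\eta/\nu\le\eta_0$, we obtain
\begin{equation}\label{Tphi}
e^{-\beta\sigma}\sim e^{\beta x},\qquad T_\phi\sim T,\qquad|T-T_\phi|\lesssim\Lambda^{1-b}.
\end{equation}
Thus $|\dot y-T_\phi|\lesssim T_\phi^{1/2}$ for $x\le0$, and integration completes the proof of (ii).

Set $\hat x=x$ before the crossing. Then $\hat x$ decreases at a rate $\sim1$, apart from one jump of size $O(\eta)$. If the jump occurs between two of the times in (iii), then $|x_0|\le1$ and $R\sim1$. With \eqref{hat1} this proves (iii).

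Estimate \eqref{hat2} holds for any solution of \eqref{ODE} in $x\le0$. So every solution reaches $x\ge2L$ backward in time, and the map in (iv) is a homeomorphism. The vector field $X$ in \eqref{ODE} satisfies $\dv(e^{\kappa x}X)=-\kappa e^{\kappa x}$. The last claim is then Liouville's formula, which extends to our $X$ by mollifying $\Psi$.
\end{proof}

\subsection{The velocity induced by one pseudo-streamline}
We measure the tangential regularity of $D$ by
\[H=\sup\frac{|D(\zeta)-D(\zeta')|}{W(x)|\ell-\ell'|^{1/2}}<\infty,\]
the supremum being over pairs on the same pseudo-streamline with $|\ell-\ell'|\le1$. For $\iota\in\{0,\iota_m\}$ let
\[U^\iota_\phi(\zeta)=\int_\R K_\iota(\zeta_\phi(\sigma)-\zeta)\beta e^{-\beta\sigma}\dd\sigma.\]
If $m=1$, then $U^1_\phi=U^0_\phi+c_\phi e^\zeta$, where $c_\phi=\int\beta e^{-\beta\sigma-\zeta_\phi(\sigma)}\dd\sigma$ is an improper integral. It converges by one integration by parts, because $\dot\zeta=-1+\ii T_\phi$ once $x<-2L$, and $1-\beta<\nu$. The mean $\av{U_\phi}$ does not depend on $\iota$.

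\begin{proposition}\label{P.U}
For $|x-x'|\le\Lambda(x)^{-b}$ we have
\begin{equation}\label{U0}
\big|\av{U_\phi}(x)-e^{\beta(x-s_\phi)}\big|\lesssim\frac{\eta_0}Mw(x),\qquad\big|\av{U_\phi}(x)-\av{U_\phi}(x')\big|\lesssim\beta w(x).
\end{equation}
If $\zeta,\zeta'$ lie on a pseudo-streamline with label not in $\phi+2\pi\Z$, and $|\ell-\ell'|\le1$, then
\begin{equation}\label{U1}
|(U^\iota_\phi)_{\ne}(\zeta)|+\frac{|U^\iota_\phi(\zeta)-U^\iota_\phi(\zeta')|}{|\ell-\ell'|^{1/2}}\lesssim\beta(1+H)W_\iota(x).
\end{equation}
\end{proposition}

\begin{proof}
Let $\sigma_-\le\sigma_+$ be the first and last times at which $\Re\zeta_\phi=x$. The mean $\av{U_\phi}(x)$ is the integral of $\beta e^{-\beta\sigma}$ over $\{\Re\zeta_\phi<x\}$, so it lies between $e^{-\beta\sigma_+}$ and $e^{-\beta\sigma_-}$. Since $\beta\eta/\nu\le\eta_0/M$, \eqref{U0} follows from Lemma \ref{L.flow}(ii) and (iii).

On the graph of $\zeta_\phi$ we have $U_\phi^\iota=\cC_\iota f$. We compare $f$ with a smooth model:
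\[f=\frac{\beta e^{-\beta\sigma}}{\dot\zeta},\qquad f_0=\frac{\beta e^{-\beta\sigma}}{-1+\ii T_\phi},\qquad|f_0|+|\dot f_0|+|\ddot f_0|\lesssim\frac{\beta e^{\beta x}}\Lambda\le\beta w.\]
By Lemma \ref{L.flow}(i) and (iii),
\begin{equation}\label{sum}
\int k_\iota(\wt x-x)\frac w\Lambda\dd\ell\sim\int k_\iota(\wt x-x)w\dd\sigma\lesssim W_\iota(x).
\end{equation}

\emph{Step 1: the difference $f-f_0$.} Lemma \ref{L.flow}(i) gives $|\mathrm dx/\mathrm d\ell|\lesssim\Lambda^{-b}$. So the $\ell$-derivatives of $T$ and $T_\phi$ are $O(\Lambda^{1-b})$, and \eqref{Tphi} yields $T-T_\phi=\cO(\Lambda^{1-b})$. By \eqref{W1},
\[g:=\frac{\dot\zeta}{-1+\ii T_\phi}-1=\frac{\ii(T-T_\phi)+\ii e^{-\kappa x}D^*}{-1+\ii T_\phi}=\cO\big((1+H)\Lambda^{-b}\big).\]
Since $|1+g|\sim1$, the function $(1+g)^{-1}-1$ obeys the same bound, which is linear in $H$. Therefore
\begin{equation}\label{ff0}
f-f_0=\cO\Big(\beta(1+H)\frac w\Lambda\Big),\qquad\frac{\dot f_0}{\dot\zeta}=\cO\Big(\beta(1+H)\frac w\Lambda\Big).
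\end{equation}
Distinct pseudo-streamlines are disjoint, so $\zeta$ and $\zeta'$ are not separated. Lemma \ref{L.C} and \eqref{sum} give \eqref{U1} for $\cC_\iota(f-f_0)$.

\emph{Step 2: the increments of $\cC_\iota f_0$.} Integration by parts gives $(\cC_\iota f_0)'=\cC_\iota(\dot f_0/\dot\zeta)$. The boundary terms vanish, because $|f_0|\lesssim\min\{e^{\beta\wt x},e^{\kappa\wt x}\}$ and $\kappa=2$ when $\iota=1$. The mean of $\cC_\iota(\dot f_0/\dot\zeta)$ is bounded by $\int_{\sigma_-}^\infty|\dot f_0|\dd\sigma\lesssim\beta w(x)$, since
\[|\dot f_0|\lesssim-\frac{\mathrm d}{\mathrm d\sigma}\,\frac{\beta e^{-\beta\sigma}}{1+T_\phi}.\]
With Lemma \ref{L.C}, \eqref{sum} and \eqref{ff0} we get $|(\cC_\iota f_0)'|\lesssim\beta(1+H)W_\iota$. We integrate this along the pseudo-streamline from $\zeta$ to $\zeta'$.

\emph{Step 3: the size of $(\cC_\iota f_0)_{\ne}$.} Let $\ell_\pm=\ell(\sigma_\pm)$. Lemma \ref{L.flow} gives $\ell_+-\ell_-\lesssim\Lambda(x)^{1-b}$. Take a partition of unity $\chi_-+\chi_0+\chi_+=1$ in $\ell$, with bounded derivatives and with supports in $\{\ell<\ell_-\}$, $[\ell_--1,\ell_++1]$ and $\{\ell>\ell_+\}$ respectively. By Lemma \ref{L.C},
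\[|(\cC_\iota(\chi_0f_0))_{\ne}(\zeta)|\lesssim\beta e^{\beta x}\Lambda^{-1}\Lambda^{1-b}=\beta w(x).\]
Let $\xi=\wt\zeta-\zeta$. On the support of $\chi_\pm$ we have $\pm\Re\xi<0$, and there
\[K_\iota(\xi)-\mathbf1_{\Re\xi<0}=-\Pi_\pm'(\xi),\qquad\Pi_\pm(\xi)=\log(1-e^{\pm\xi})+\iota e^{-\xi},\]
with the principal logarithm. The singularities of $\Pi_\pm$ are logarithmic, so the integral of $|\Pi_\pm|$ over an arc of $\ell$-length $1$ is $O(k_\iota(\wt x-x))$. Integrating by parts and using \eqref{sum}, we find
\[|(\cC_\iota(\chi_\pm f_0))_{\ne}(\zeta)|\le\int|\Pi_\pm|\big(|f_0\chi_\pm'|\dd\ell+\chi_\pm|\dot f_0|\dd\sigma\big)\lesssim\beta W_\iota(x).\qedhere\]
\end{proof}

\subsection{The fixed point}
Let $q$ be a bounded, real, $2\pi$-periodic function with $\int_0^{2\pi}q=1$ and $\int_0^{2\pi}|q|\le M$. By Lemma \ref{L.flow}(ii),
\[a:=\int_0^{2\pi}e^{-\beta s_\phi}q(\phi)\dd\phi=1+O(\eta_0).\]
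Let $\Omega$ be the image on the cylinder of the measure $a^{-1}\beta e^{-\beta\sigma}q(\phi)\dd\sigma\dd\phi$ on $\R\times[0,2\pi)$. By Lemma \ref{L.flow}(iv), its density is
\begin{equation}\label{dens}
a^{-1}\beta q(\phi)e^{\nu\sigma+\kappa x}=O(\|q\|_{L^\infty}e^{\beta x}).
\end{equation}
Let $c=a^{-1}\int_0^{2\pi}c_\phi q\dd\phi$ if $m=1$, and $c=0$ otherwise. Let $\wt V=\wt\Psi_x-\ii\wt\Psi_y$ be the right-hand side of \eqref{V}. At every point,
\begin{equation}\label{super}
\wt V=a^{-1}\int_0^{2\pi}U^{\iota_m}_\phi q\dd\phi,\qquad\wt V-ce^\zeta=a^{-1}\int_0^{2\pi}U^0_\phi q\dd\phi.
\end{equation}

\begin{proposition}\label{P.fix}
There is an absolute $\varepsilon_1\in(0,1/5]$ with the following property. If $M^2\beta\kappa/\nu\le\varepsilon_1$, then for all $q$ and $L$ as above there is $D\in\mathcal D_L$ such that
\[V=\wt V\ \text{ for }|x|\le L,\qquad H\le1,\qquad|\wt V-ce^\zeta|\lesssim e^{\beta x},\qquad|c|\lesssim1.\]
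\end{proposition}

\begin{proof}
Let $\chi_L(x)=\chi(x/L)$, where $\chi\in C_c^\infty((-2,2);[0,1])$ equals $1$ on $[-1,1]$. Set
\[\widehat D=\chi_L(\wt V-e^{\beta x})+\chi_L'\wt\Psi_{\ne},\qquad\mathcal F[D]=\frac{\widehat D}{\max\{1,\|\widehat D\|\}}.\]
Since $\widehat D=\chi_L(\av{\wt V}-e^{\beta x})+(\partial_x-\ii\partial_y)(\chi_L\wt\Psi_{\ne})$, it has the form $\Phi_x-\ii\Phi_y$.

There is a time $\sigma_1$, independent of $D$ and $\phi$, after which $\Re\zeta_\phi<-2L$. Hence $s_\phi$ and $c_\phi$ are continuous functions of the arc $\zeta_\phi|_{[-2L,\sigma_1]}$, and they are bounded independently of $D$. By \eqref{dens}, it follows that $\|\bar\partial\widehat D\|_{L^\infty}\le R_0$ for some $R_0=R_0(q,L,m,\mu)$. So $\mathcal F$ maps the set
\[\{D\in\mathcal D_L:\|\bar\partial D\|_{L^\infty}\le R_0\}\]
into itself. This set is convex, and it is compact for uniform convergence.

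Suppose that $D_n\to D$ in this set. By uniqueness for \eqref{ODE}, the pseudo-streamlines converge locally uniformly. Then $a$ and $c$ converge, the measures $\Omega$ converge weakly under the bound \eqref{dens}, and $\wt V$ converges locally uniformly. The norm $\|\cdot\|$ is continuous for uniform convergence of functions supported in $|x|\le2L$. Thus $\mathcal F$ is continuous, and Schauder's theorem gives $D=\lambda\widehat D$ with $\lambda=1/\max\{1,\|\widehat D\|\}$.

We show that $\lambda=1$. Let $\delta=M\beta\le\varepsilon_1$. By \eqref{super}, \eqref{W2}, Proposition \ref{P.U} and the choice of $a$,
\[|\av{\wt V}-e^{\beta x}|\lesssim\eta_0w,\qquad|\wt V_{\ne}|+|\wt\Psi_{\ne}|\lesssim\delta(1+H)W.\]
Along a pseudo-streamline, the H\"older quotients of $\wt V$ are $O(\delta(1+H)W)$ by \eqref{U1}, and those of $e^{\beta x}$ are $O(\beta w)$. Also $|\chi_L'|+|\chi_L''|\lesssim\beta$. Therefore $H\lesssim\delta(1+H)$. Since $H$ is finite, $H\le1$ if $\varepsilon_1$ is small.

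Now let $|x-x'|\le\Lambda(x)^{-b}$. The bounds above and \eqref{U0} give
\[|\av{\widehat D}|\lesssim\eta_0w,\qquad|\av{\widehat D}(x)-\av{\widehat D}(x')|\lesssim\delta w(x),\qquad|\widehat D_{\ne}|\lesssim\delta W.\]
Hence $\|\widehat D\|\lesssim\eta_0+\delta/\eta\le\eta_0+\varepsilon_1/\eta_0$. We fix $\eta_0$ and then $\varepsilon_1$ so that $\|\widehat D\|<1$. Then $\lambda=1$, and $V=\wt V$ for $|x|\le L$.

The bound on $\wt V-ce^\zeta$ is the case $\iota=0$ of Proposition \ref{P.U}. Comparing it with the bound on $V$ at $x=0$ gives $|c|\lesssim1$.
\end{proof}

\section{Proof of Proposition \ref{P1}}\label{S5}

\subsection{Passage to vortex sheets}
Let $\phi_j=m\alpha_j$. For large $L$, apply Proposition \ref{P.fix} with the periodic extension of
\[q_L=\frac L2\sum_jc_j\mathbf1_{\{|\phi-\phi_j|<1/L\}}.\]
All constants below are independent of $L$. Regard $\zeta_\phi$ and $\sigma=\sigma_\phi$ as functions of $\ell$. By Lemma \ref{L.flow} and $H\le1$, they are bounded in $C^{1,1/2}_{\rm loc}(\R)$ for bounded $\phi$. We claim that
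\begin{equation}\label{bilip}
|\zeta_\phi(\ell)-\zeta_{\phi'}(\ell)|\sim|\phi-\phi'|\qquad\text{for bounded }\ell,\phi,\phi'.
\end{equation}
Indeed, each pseudo-streamline spends a time $\sim|I|$ over an interval $I$ of values of $\ell$. By Lemma \ref{L.flow}(iv), the area between the two graphs over $I$ is $\sim|I|\,|\phi-\phi'|$. Shrinking $I$ to a point gives \eqref{bilip}.

Let $L\to\infty$ along a sequence on which $a$ and $c$ converge and
\[\zeta_{\phi_j}(\ell)\to\zeta_j(\ell),\qquad\frac{\pi\mu L}a\int_{|\phi-\phi_j|<1/L}e^{-\beta\sigma_\phi(\ell)}\dd\phi\to\gamma_j(\ell)\qquad\text{in }C^1_{\rm loc}(\R).\]
The limits belong to $C^{1,1/2}_{\rm loc}$. By \eqref{bilip}, the whole $j$-th bundle converges to $\zeta_j$, and the graphs $\zeta_j+2\pi\ii n$ are pairwise disjoint. Along $\zeta_j$, Lemma \ref{L.flow} gives
\[\gamma_j\sim e^{\beta x},\quad-\gamma_j'\sim\frac{e^{\beta x}}\Lambda,\quad\lim_{x\to+\infty}\gamma_je^{-\beta x}=\frac{2\pi\mu}a,\quad|\nu(y-\phi_j)-T|\lesssim T^{1/2}.\]
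Parametrize $z_j=e^{\zeta_j/m}$ by $\gamma=\gamma_j$, and put $z_c=-\ii c^*$. Since $\nu(y-\phi_j)=\theta_j/\mu$ and $T=r_j^{-1/\mu}$, these relations give (S1) with $B=\mu^\mu$, the common limit $d$, and the last bound in \eqref{adm}. For the monotonicity of $\theta_j$ we use that $\mathrm dy/\mathrm d\ell\sim T/\Lambda$ when $x\le0$. If $m\ge2$, this holds everywhere and $y-\phi_j\sim T$, which is (S2). If $m\ge3$, we also have $-\mathrm dx/\mathrm dy\sim1/T$. This is (S3), except for the limit at the center.

The measures $\Omega$ converge weakly to the sheet measure in \eqref{V}. Their supports converge locally, and their total variations on $\{\wt x<x\}$ are $O(e^{\beta x})$. So the fields $V$ converge off the sheets, and locally boundedly, to the field \eqref{V} of the limit profile. The limit inherits the bounds
\begin{equation}\label{Vlim}
|V-ce^\zeta|\lesssim e^{\beta x},\qquad|V-e^{\beta x}|\lesssim w\quad(x\le0).
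\end{equation}
For $|z|\le1$ we have $w=|z|^{p+b(2-p)}\le|z|^{3/2}$. This completes the proof of \eqref{adm}.

For finite $L$, the definition of $\Omega$ gives $\dv(X\Omega)+\beta\Omega=0$, where $X$ is the field in \eqref{ODE}. On $|x|<L$ we have $\Delta\Psi=2\pi\Omega$. Since $\beta\mu m=2\mu-1$, the locally bounded vorticity $\omega=\operatorname{curl}v$ satisfies there
\[\dv\big((v-\mu z)\omega\big)+(2\mu-1)\omega=0,\]
which is \eqref{ssE}. By dominated convergence, the limit satisfies \eqref{ssE} in $\CC\setminus\{0\}$.

\subsection{The slope at the center}
Let $m\ge3$. It remains to prove that $T\,\mathrm dx/\mathrm dy\to-1$ along $\zeta_j$ as $x\to-\infty$.

Let $v_K=\mu r^{p-1}e_\theta$ be the radial vortex, and write $v-v_K=\nabla^\perp\psi$ with $\psi(0)=0$. As $b=1$, \eqref{Vlim} gives $|\nabla\psi|\lesssim r$ for $r\le1$. So the family $\epsilon^{-2}\psi(\epsilon z)$ is locally equi-Lipschitz. Let $\psi_\infty$ be a locally uniform limit along a sequence $\epsilon\to0$. Then $|\psi_\infty|\lesssim r^2$ on $\CC$.

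Subtract from \eqref{ssE} the same equation for $v_K$, and rescale. The products of $v_K$ and $\nabla^\perp\psi$ remain, and all other terms carry a factor $\epsilon^{2-p}$. Hence $\psi_\infty$ solves the steady Euler equation linearized at $v_K$:
\begin{equation}\label{lin}
\partial_\theta\big(r^2\Delta\psi_\infty+p(2-p)\psi_\infty\big)=0\qquad\text{in }\CC\setminus\{0\}.
\end{equation}
Its angular mode $k\in m\Z\setminus\{0\}$ is a combination of the powers $r^{\pm\sqrt{k^2-p(2-p)}}$. Since $k^2-p(2-p)\ge8$, the bound by $r^2$ forces this mode to vanish. Thus every limit is radial, that is, $\Psi_{\ne}=o(e^{\kappa x})$ as $x\to-\infty$.

The identity $\mathrm d\Psi=-e^{\kappa x}\dd y$ from \eqref{Psi} passes to the limit along $\zeta_j$. So, uniformly over intervals $I$ of values of $y$ with $|I|\le1$,
\[\int_I\Big(\av V\frac{\mathrm dx}{\mathrm dy}+e^{\kappa x}\Big)\dd y=o(e^{\kappa x}).\]
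Since $e^{-\kappa x}\av V=T+O(1)$ and $\mathrm dx/\mathrm dy=O(1/T)$, this means that $\int_I(T\,\mathrm dx/\mathrm dy+1)\dd y\to0$. For finite $L$ and $x\le0$, the bound $H\le1$ gives
\[T\frac{\mathrm dx}{\mathrm dy}=\frac{-1+e^{-\kappa x}\Im D}{1+e^{-\beta x}\Re D}=\cO(1).\]
This H\"older bound passes to the limit. The integrand $T\,\mathrm dx/\mathrm dy+1$ is therefore uniformly continuous, and it tends to $0$. Proposition \ref{P1} is proved. \qed

\begin{remark}\label{R}
For $m\le2$, \eqref{lin} admits the mode $k=2$, with exponent $\sqrt{4-p(2-p)}<2$. Its radial velocity exceeds $\mu r$ near the center; compare the elliptical turns found in \cite{Mo}. This suggests that (S3) fails for $m\le2$. We do not prove it.
\end{remark}

\section{Proof of Proposition \ref{P2}}\label{S6}

Here $N=1$, we take $\alpha_1=0$, and $\kappa=\beta+\nu$ is below a small absolute constant. The ratio $\beta/\nu=2\mu-1$ is arbitrary. For a curve $\zeta(\sigma)$ put
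\[S=e^{-\beta\sigma-\kappa x},\qquad G(\sigma)=\beta\pv\int_\R\frac{e^{-\beta s}\dd s}{1-e^{\zeta(\sigma+s)-\zeta(\sigma)}}.\]
By \eqref{ODE}, the equation to be solved is $\dot\zeta=-1+\ii SG^*$.

\subsection{The logarithmic spiral approximation}
If $\dot\zeta=-A$ is constant, then $G$ equals
\[g(A):=\frac{\pi\beta}A\cot\frac{\pi\beta}A=\sum_{n\in\Z}\frac\beta{\beta+nA}.\]
This is the self-induced velocity of a logarithmic spiral; compare \cite{Al}. Sums over $n$ are always taken symmetrically. In this section $\partial=S\,\mathrm d/\mathrm dS$.

\begin{lemma}\label{L.G0}
There are smooth functions $G_0(S)$ and $A_0(S)=1-\ii SG_0^*$ on $\R_+$ such that $G_0=g(A_0)$ and
\[|G_0-1|+|\partial G_0|+|\partial^2G_0|\lesssim\frac{\beta^2}{(1+S)^2},\qquad-\Im G_0\sim\frac{\beta^2S}{(1+S)^4}.\]
\end{lemma}

\begin{proof}
On the disc $|G-1|\le\frac1{4(1+S)}$, the number $A=1-\ii SG^*$ satisfies $\Re A\sim1$ and $-\Im A\sim S$. For $k\le2$, the $k$-th derivative of $g-1$ at $A$ is $O(\beta^2(1+S)^{-2-k})$. So $G\mapsto g(1-\ii SG^*)$ is a contraction of this disc, and implicit differentiation gives the first estimate.

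Next, $g=1-\frac{\pi^2}3u+\cdots$ is a power series in $u=\beta^2/A^2$ with real coefficients. Hence $\Im g=-\frac{\pi^2}3(1+O(|u|))\Im u$. Finally, $\Im u=-2\beta^2\Re A\,\Im A/|A|^4$.
\end{proof}

Because of the sign of $\Im G_0$,
\[h(S):=\nu-\kappa S\Im G_0\sim\nu+\frac{\kappa\beta^2S^2}{(1+S)^4}\]
is positive however small $\nu$ is. We have $\nu\le h\lesssim\kappa$ and $|\partial h|\lesssim1$. Let
\[\rho(S)=\frac{h(S)}{(1+S)^2},\qquad\tau(S)=\int_1^S\frac{1+S'}{S'h(S')}\dd S'.\]
Let $\mathcal K$ be the set of functions $E:\R_+\to\CC$ such that $|E|\le\rho$ and
\[|E(S)-E(S')|\le\rho(S)|\tau(S)-\tau(S')|^{1/2}\qquad\text{if }|\tau(S)-\tau(S')|\le1.\]
It is convex, and it is compact for locally uniform convergence.

Given $E\in\mathcal K$, we define $S(\sigma)$ and a curve $\zeta(\sigma)$ by
\begin{gather*}
\dot S/S=h(S)-\kappa S\Im E(S),\qquad S(0)=1,\\
x=-\frac{\beta\sigma+\log S}\kappa,\qquad y=\int_{-\infty}^\sigma S\Re(G_0+E)\dd\sigma'.
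\end{gather*}
Since $\dot S/S\sim h$, the first equation is solved by separation of variables, and $S:\R\to\R_+$ is a bijection. A direct computation gives
\begin{equation}\label{curve}
\dot\zeta=-A,\quad A=A_0-\ii SE^*,\qquad|\dot x+1|\lesssim\frac{\kappa S}{(1+S)^2},\qquad\dot y\sim S.
\end{equation}
So $\zeta$ is a graph on which $x$ is strictly decreasing, and $\mathrm d\ell\sim(1+S)\dd\sigma\sim\mathrm d\tau$. In particular $E=\cO(\rho)$ on it. Moreover,
\begin{equation}\label{slow}
\rho(S(\sigma+s))\lesssim e^{C\kappa|s|}\rho(S(\sigma)).
\end{equation}

\subsection{The error estimate}

\begin{lemma}\label{L.err}
For every $E\in\mathcal K$ we have $G-G_0(S)=\cO(\beta\rho)$.
\end{lemma}

\begin{proof}
We expand the kernel in a series, as in \cite{SWZ2}. For a bounded function $F$ put
\[J_nF(\sigma)=\int_0^{\pm\infty}e^{-\beta s+n(\zeta(\sigma+s)-\zeta(\sigma))}F(\sigma+s)\dd s,\]
with $+\infty$ for $n\ge0$ and $-\infty$ for $n<0$. For $n\ne0$ and bounded $Q\in C^1$,
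\begin{equation}\label{J}
\frac{\mathrm d}{\mathrm d\sigma}J_nF=(\beta+nA)J_nF-F,\qquad J_n\big((\beta+nA)Q-\dot Q\big)=Q.
\end{equation}
Let $F=\cO(1)$ and $f=e^{-\beta\sigma}F/\dot\zeta$. Since $x$ is decreasing, the function
\begin{equation}\label{Four}
\vartheta\mapsto e^{\beta\sigma}\cC_0f(\zeta(\sigma)+\ii\vartheta)\quad\text{has the Fourier series}\quad\sum_nJ_nF(\sigma)e^{-\ii n\vartheta}.
\end{equation}
By Lemma \ref{L.C}, it is H\"older continuous on $(0,2\pi)$. By Dini's test, $\sum_nJ_nF$ converges to the average of its two limits at $\vartheta=0$. By the Plemelj formulas, this average is the principal value. In particular $G=1+\beta\sum_{n\ne0}J_n1$.

For $n\ne0$ let
\[\lambda_n=\beta+nA_0,\qquad P_n=h\lambda_n^{-1}\partial(\lambda_n^{-1}),\qquad Q_n=\lambda_n^{-1}+P_n.\]
For $k\le2$ we have $|\partial^k(\lambda_n^{-1})|\lesssim|n|^{-1}(1+S)^{-1}$. Hence $|P_n|+|\dot P_n|\lesssim\rho/n^2$. Using $\beta+nA=\lambda_n-\ii nSE^*$ and the equation for $S$, we find
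\[1-(\beta+nA)Q_n+\dot Q_n=\ii nSE^*Q_n-\kappa S(\Im E)\,\partial(\lambda_n^{-1})+\dot P_n.\]
Since $nQ_n=A_0^{-1}+O(|n|^{-1}(1+S)^{-2})$, the right-hand side equals $F+R_n$, where
\[F=\ii SE^*/A_0=\cO(\rho),\qquad|R_n|\lesssim\rho/|n|.\]
By \eqref{J},
\begin{equation}\label{Jn1}
J_n1=\lambda_n^{-1}+P_n+J_nR_n+J_nF.
\end{equation}

We sum the four terms over $n\neq0$. First, $1+\beta\sum\lambda_n^{-1}=g(A_0)=G_0$. Second, $\sum P_n=\cO(\rho)$. Third, \eqref{curve} and \eqref{slow} give $|J_nR_n|\lesssim\rho/n^2$, and then \eqref{J} bounds the $\ell$-derivative of $J_nR_n$ by $C\rho/|n|$. So $J_nR_n=\cO(\rho|n|^{-3/2})$, which is summable.

For the last term, $F$ does not depend on $n$, and $f=\cO(e^{-\beta\sigma}\rho/(1+S))$. By \eqref{slow}, Lemma \ref{L.C} applies with $I\lesssim e^{-\beta\sigma}\rho$. The mean $\av{\cC_0f}$ has $\ell$-derivative $O(|f|)$ along the curve. Hence both boundary values of $(\cC_0f)_{\ne}$ are $\cO(e^{-\beta\sigma}\rho)$, and $\sum_{n\ne0}J_nF=\cO(\rho)$.
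\end{proof}

\subsection{Conclusion}
Define $\wt E$ by $\wt E(S(\sigma))=G(\sigma)-G_0(S(\sigma))$. Since $\beta\le\kappa$ is small, Lemma \ref{L.err} shows that $\wt E\in\mathcal K$.

The map $E\mapsto\wt E$ is continuous. Indeed, if $E_k\to E$ in $\mathcal K$, the curves converge in $C^1_{\rm loc}$ and are bounded in $C^{1,1/2}_{\rm loc}$. After we subtract $\mathbf 1_{|s|<1}/(A(\sigma)s)$ from the integrand of $G$, dominated convergence applies. So $\wt E_k\to\wt E$ pointwise, and hence in the compact set $\mathcal K$. The Schauder-Tychonoff theorem gives a fixed point, and its curve solves $\dot\zeta=-1+\ii SG^*$.

We check admissibility, now with constants depending on $m$ and $\mu$. Since $\dot S/S\gtrsim\nu$, \eqref{curve} shows that $x+\sigma$ has finite limits at $\pm\infty$. So $Se^{-\nu\sigma}$, $S/T$ and $\gamma e^{-\beta x}$ have positive limits at both ends. It follows that $y\sim S$ and $-y\,\mathrm dx/\mathrm dy\sim1$. As $\sigma\to+\infty$ we have $\dot y/S\to1$, hence $\nu y/S\to1$ and $y\,\mathrm dx/\mathrm dy\to-1/\nu$. This gives (S1)--(S3), the limit $d$, and the last bound in \eqref{adm}.

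On the circle $\Re\zeta=x(\sigma)$ we have $\av V=e^{-\beta\sigma}$. Also $\lambda_n^{-1}=(nA_0)^{-1}+O(n^{-2}(1+S)^{-2})$, and $\sum_{n\ne0}e^{-\ii n\vartheta}/n$ is bounded. So \eqref{Four}, \eqref{Jn1} and the estimates following \eqref{Jn1} give $|V_{\ne}|\lesssim e^{-\beta\sigma}/(1+S)$. Thus $|v|\lesssim|z|^{p-1}$ and $|v_{\ne}|\lesssim|z|$, and \eqref{adm} holds. \qed

\section{Proof of Proposition \ref{P3} and Theorem \ref{T3}}\label{S7}

\subsection{The jump conditions}
The equivalence in Proposition \ref{P3} is of a classical type; see \cite{LNS}. We give the short argument in the self-similar setting.

Consider a small disc that meets the sheets in a single arc $\Sigma$, say of $z_j$. Let $\mathbf t=z_j'/|z_j'|$ and $\mathbf n=\ii\mathbf t$, and let $[\,\cdot\,]$ denote the jump in the direction $\mathbf n$. By the Plemelj formulas, $v$ is continuous up to $\Sigma$ from each side, the average of its two limits is $v(z_j)$, and
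\[[v]=-\frac{c_j}m\frac{\mathbf t}{|z_j'|}\ne0.\]
On each side $v=\nabla\Phi$ with $\Phi$ harmonic, and $[\Phi]+c_j\gamma/m$ is constant. Put $\mathcal B=(2\mu-1)\Phi-\mu z\cdot v+|v|^2/2$. The bracket in \eqref{ssE} equals
\[\nabla\mathcal B+\Big([v]\,\big((v-\mu z)\cdot\mathbf n\big)-[\mathcal B]\,\mathbf n\Big)\delta_\Sigma.\]
A vector measure on $\Sigma$ is a gradient exactly when it is a constant multiple of $\mathbf n\delta_\Sigma$. So \eqref{ssE} holds in $\CC\setminus\{0\}$ if and only if, along each sheet,
\[(v(z_j)-\mu z_j)\cdot\mathbf n=0,\qquad(2\mu-1)\gamma+\frac{(v(z_j)-\mu z_j)\cdot\mathbf t}{|z_j'|}=\text{const}.\]
By \eqref{adm}, the last expression is $O(r_j^p)$ as $\gamma\to0$. So the constant can only be $0$, and the two conditions are equivalent to \eqref{ssBR}.

\subsection{Weak solutions in the whole plane}
We remove the origin by a cutoff argument similar to the one in \cite{SWZ1,SWZ2}. For $\varphi\in C_c^\infty(\R^2)$ let
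\[\mathcal E(\varphi)=\int_{\R^2}v\cdot\big((v-\mu z)\cdot\nabla\big)\nabla^\perp\varphi-(3\mu-1)v\cdot\nabla^\perp\varphi.\]
Let $\chi_\epsilon=\chi(|z|/\epsilon)$. Since \eqref{ssE} holds away from $0$, we have $\mathcal E(\varphi)=\mathcal E(\varphi\chi_\epsilon)$. Write $v=v_0+v_{\ne}$, where $v_0$ is azimuthal and rotation invariant. We estimate the terms of $\mathcal E(\varphi\chi_\epsilon)$ by \eqref{adm}.
\begin{itemize}
\item The terms linear in $v$ are $O(\epsilon^p)$, and the term quadratic in $v_{\ne}$ is $O(\epsilon)$.
\item The term quadratic in $v_0$ is zero. Indeed, we may average the test function over rotations, and the integrand vanishes for radial test functions.
\item The mixed terms vanish on the radial function $\varphi(0)\chi_\epsilon$. Since $|\nabla^2((\varphi-\varphi(0))\chi_\epsilon)|\lesssim1/\epsilon$, what remains of them is $O(\epsilon^{p+1/2})$.
\end{itemize}
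Hence $\mathcal E(\varphi)=0$, and \eqref{ssE} holds in $\R^2$. Replacing $v$ by $v(\cdot-z_c)+\mu z_c$ translates the bracket in \eqref{ssE} and adds a constant vector to it. So the Biot-Savart velocity
\[u(t,z)=t^{\mu-1}\big(v(t^{-\mu}z-z_c)+\mu z_c\big)\]
solves \eqref{Euler} weakly for $t>0$.

If $d=p^{1/p}$, then \eqref{ansatz} attains the data in \eqref{BR}, locally uniformly in $\Gamma>0$. Also $|Z_j-t^\mu z_c|\sim\Gamma^{1/p}$ uniformly in $t$. By dominated convergence in the Biot-Savart integral, $u(t)\to u(t_0)$ almost everywhere as $t\to t_0\ge0$. The bound $|u|\lesssim|z-t^\mu z_c|^{p-1}$ makes $|u|^2$ locally uniformly integrable, so the convergence holds in $L^2_{\rm loc}$. This proves (S4) and Proposition \ref{P3}. \qed

\subsection{Proof of Theorem \ref{T3}}
We may take $\alpha_1=0$. The hypothesis means that $1/2<\beta<1$. Suppose that $z=z_1=re^{\ii\theta}$ is such a solution. The initial condition says that $z(\gamma)/(p\gamma)^{1/p}\to1$ as $\gamma\to\infty$. Up to normalization, the stream function on the sheet is
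\[\psi(\gamma)=\int_0^\infty\log\frac{|z(\gamma)^m-z(\gamma')^m|}{\max\{1,r(\gamma')\}^m}\dd\gamma'.\]
Since $r$ is strictly increasing, the only singularity of the integrand is at $\gamma'=\gamma$.

Near this point the curve $z^m$ is a Lipschitz graph. On such a graph, the maximal truncated Cauchy integral is bounded in $L^2$ and the principal value exists almost everywhere \cite{CMM}. Replace the numerator in the logarithm by its maximum with $\epsilon$, differentiate in $\gamma$, and let $\epsilon\to0$. By dominated convergence, $\psi$ is locally absolutely continuous, and by \eqref{v} and \eqref{ssBR},
\[\psi'=\Re\big(2\pi\ii m\,z'\,v(z)^*\big)=-2\pi m\mu\,r^2\theta'\qquad\text{a.e.}\]
So $\psi$ is non-decreasing for large $\gamma$, and $\liminf_{\gamma\to\infty}\psi(\gamma)/\gamma\ge0$.

On the other hand, substitute $\gamma'=\gamma s$. As $\gamma\to\infty$, the integrand tends to $\log|1-s^{-1/\beta}|$. For $\gamma\ge1$ it is bounded above by the integrable function $\log(1+Cs^{-1/\beta})$. Fatou's lemma gives
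\[\limsup_{\gamma\to\infty}\frac{\psi(\gamma)}\gamma\le\int_0^\infty\log|1-s^{-1/\beta}|\dd s=\pv\int_0^\infty\frac{t^{\beta-1}}{1-t}\dd t=\pi\cot\pi\beta<0.\]
This is a contradiction. \qed

\end{document}
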